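\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\su}{\mathsf u}
\newcommand{\sF}{\mathsf F}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}

\title[Generic spectral determination with circle symmetry]{Generic Spectral Determination of Analytic Riemannian Manifolds with Circle Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
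Let $M$ be a closed, simply connected real analytic manifold of dimension $n\ge3$ with a free circle action. We prove that the Laplace spectrum is injective, up to isometry, on a dense $G_\delta$ set of invariant real analytic metrics. These metrics depend on $n(n-1)/2$ free functions of $n-1$ variables. The main step is local: the quantum Birkhoff normal form (QBNF) at one geodesic orbit generically determines the full Taylor series of the metric, up to changes of coordinates. For semifree actions we obtain the corresponding result for the equivariant spectrum.
\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of the Laplacian do not always determine a closed Riemannian manifold. Milnor found isospectral flat tori \cite{Mil64}, and Gordon and Schueth constructed isospectral, non-isometric metrics on spheres \cite{Gor01,Sch01}. Such examples rely on special structure, and one expects a typical metric to be audible. Positive results are nevertheless scarce; see the survey \cite{Zel14}. They concern particular metrics \cite{Tan73}, deformations in negative curvature \cite{GK80,CS98}, or classes so symmetric that the unknown is a function of one variable.

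The model for the last type is a surface with a circle action. Br\"uning--Heintze treated mirror symmetric surfaces of revolution \cite{BH84}. Zelditch proved that simple analytic surfaces of revolution are spectrally determined within their class \cite{Zel98b}. The equivariant spectrum, in which each eigenvalue is labeled by its weight, was studied in \cite{DGS16,DMS16}. For surfaces the circle action makes the geodesic flow integrable. In dimension $n\ge3$ it does not, and an invariant metric involves $n(n-1)/2$ unknown functions of $n-1$ variables. To our knowledge it has been open whether the spectrum, or even the equivariant spectrum, determines a generic metric of this kind. Some genericity is needed, since Schueth's examples are invariant under the Hopf action.

The wave trace at a nonresonant closed geodesic determines a quantum Birkhoff normal form \cite{Gui96,Zel98a,ISZ02}. The difficulty is to recover the geometry from it. For Euclidean Schr\"odinger operators at a potential well this was done under reflection symmetries \cite{GU07,Wang26,Wei26}. Wave invariants have been used similarly for symmetric analytic domains \cite{Zel09,HZ10}. In those results the kinetic energy is known and the unknown is one scalar function. More general Hamiltonians have been recovered with the help of additional observables \cite{HP12}.

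Our starting point is the work of Wei \cite{Wei26} on planar wells with one reflection symmetry, from which we take two ideas. First, Taylor coefficients that are invisible in the lowest layers of the QBNF reappear in higher layers, through powers of a third-order operator built from the cubic term. Second, false solutions can be excluded by varying high-order coefficients along the incidence relation of equal normal forms. We apply these ideas to all layers at once. This recovers the principal symbol of the operator, and settles the generic problem for analytic metrics invariant under a free circle action.

\subsection{Statement of the main results}

Let $(M,G)$ be a closed connected real analytic Riemannian manifold of dimension $n=d+1\ge3$, with an isometric action of $\R/2\pi\Z$. A \emph{geodesic orbit} is an orbit $\gamma$ with trivial isotropy which is a geodesic. Rescale $G$ so that $\gamma$ has length $2\pi$. There are coordinates $(t,x)\in\R/2\pi\Z\times\R^d$ near $\gamma=\{x=0\}$ in which the action translates $t$ and
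\begin{equation}\label{eq:G}
G=w(x)^2(dt+A)^2+g,\qquad w(0)=1,\quad dw(0)=0,\quad A(0)=0.
\end{equation}
Here $g$ is a metric and $A$ a one-form in $x$. The dual metric is $q(x,p,\kappa)=\kappa^2w^{-2}+|p-\kappa A|_g^2$. The Taylor series of $G$ is encoded by
\[
H(x,p):=q(x,p,1)=1+H_2+H_3+\cdots,
\]
where $H_m$ is homogeneous of degree $m$ in $(x,p)$ and of degree at most two in $p$. The form \eqref{eq:G} is preserved by the changes
\begin{equation}\label{eq:change}
(t,x)\longmapsto(\pm t+\varphi(x),\chi(x)),\qquad \varphi=O(|x|^2),\quad\chi(0)=0.
\end{equation}
We call $\chi$ a \emph{point change}, $\varphi$ a \emph{gauge change}, and $t\mapsto-t$ the \emph{reversal}. The eigenvalues of the linear Hamiltonian system of $-H_2/2$ are written $\pm\omega_1,\dots,\pm\omega_d$. The $\omega_i$ are the \emph{frequencies}.

\begin{definition}
The orbit $\gamma$, or the Taylor series of $G$ at $\gamma$, is
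\begin{itemize}
\item \emph{generic} if, in some coordinates \eqref{eq:G}, the coefficients of $H_2,H_3,\dots$ are algebraically independent over $\Q$;
\item \emph{transversal} if the numbers $\pm\omega_i$ are distinct, and any $d$ eigenvectors, one from each pair, have linearly independent $x$-components.
\end{itemize}
\end{definition}

Transversality is an open dense condition on $H_2$, and generic orbits are transversal. If the frequencies are rationally independent, $G$ has a QBNF
\[
B=1+\sum_i\omega_iI_i+\cdots\in\C[[I_1,\dots,I_d,h]],
\]
constructed in Section~\ref{sec:formal}. Objects attached to a second metric carry a tilde.

\begin{theorem}\label{thm:main}
Let $G,\wt G$ be real Taylor series of the form \eqref{eq:G}. Suppose that $G$ is generic, and that $\wt G$ is transversal with rationally independent frequencies. If, for some labeling of the frequencies, $\wt B-B$ is a linear combination of $I_1,\dots,I_d$, then $G$ and $\wt G$ differ by a real formal change \eqref{eq:change}.
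\end{theorem}

The frequencies are not assumed to agree, because the wave trace gives them only modulo $\sqrt{-1}\,\Z$.

Call a geodesic orbit of length $L$ \emph{simple} if, for each $r\ge1$, its $r$th iterate is nondegenerate and is the only closed geodesic of length $rL$, up to orientation. The next statement has the form of the results in \cite{Zel09,HZ10}, with one length prescribed.

\begin{theorem}\label{thm:marked}
Let $(M,G)$ and $(\wt M,\wt G)$ have simple geodesic orbits $\gamma,\wt\gamma$ of the same length, with $\gamma$ generic and $\wt\gamma$ transversal. If the Laplace spectra agree, then the universal Riemannian covers of $M$ and $\wt M$ are isometric.
\end{theorem}

For free actions no length has to be prescribed. Let $X$ be a separable Banach space of invariant real analytic symmetric $2$-tensors on $M$. We assume that $X$ is continuously included in $C^\infty$ and is dense among invariant smooth tensors. An example is the space of invariant tensors with a square integrable holomorphic extension to a fixed small Grauert tube. Every invariant analytic metric lies in such a space. Let $X_+\subset X$ be the open cone of metrics.

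\begin{theorem}\label{thm:generic}
Suppose that the action on $M$ is free. There is a dense $G_\delta$ set $\mathcal G\subset X_+$ such that any two isospectral metrics in $\mathcal G$ have isometric universal covers. In particular, if $M$ is simply connected, the Laplace spectrum is injective on $\mathcal G$ up to isometry.
\end{theorem}

This applies, for instance, to the Hopf-invariant metrics on $S^3,S^5,\dots$. The next theorem covers spheres of every dimension $n\ge3$. The \emph{equivariant spectrum} lists, for each $k\in\Z$, the eigenvalues on functions of weight $k$. An action is \emph{semifree} if it is nontrivial and free outside its fixed set.

\begin{theorem}\label{thm:equiv}
Let $(M,G)$ and $(\wt M,\wt G)$ carry semifree actions. Suppose that in each of them the orbit length has a nondegenerate global maximum at a single orbit $\gamma$, respectively $\wt\gamma$, with $\gamma$ generic and $\wt\gamma$ transversal. If the equivariant spectra agree, then the universal covers are isometric. The hypotheses on $G$ hold on a dense $G_\delta$ subset of $X_+$.
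\end{theorem}

We make no claim about comparison metrics without symmetry, and in Theorem~\ref{thm:generic} both metrics lie in $\mathcal G$. Universal covers appear because the method is local. It does not see a closed one-form added to the connection.

\subsection*{Idea of the proof and organization}

Section~\ref{sec:formal} constructs the QBNF and computes its first variation. In Section~\ref{sec:phase} we sum the layers. The powers of the third-order operator then exponentiate, and the first variation becomes an oscillatory kernel with a classical phase $\psi$. All components of the metric share this phase.

Section~\ref{sec:HJ} contains the incidence argument. For generic $G$, every high-order variation of $w$ is matched by some variation of $\wt G$. An operator that annihilates the first variation at $\wt G$ therefore annihilates these variations at $G$. Its principal symbol shows that $\psi$ and $\wt\psi$ solve the same Hamilton--Jacobi equation. The general plan of recovering a generic point from the tangent space to the image of a map is familiar from generic Torelli theorems \cite{Don83}.

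In Section~\ref{sec:recovery} we show that this equation determines $\psi$ up to a point change, and that $\psi$ determines the metric up to gauge and reversal. Section~\ref{sec:spectral} passes to spectral data. The appendix proves the genericity statements.

\section{Formal normal form and its first variation}\label{sec:formal}

In Sections~\ref{sec:formal}--\ref{sec:recovery} metrics are formal. Their coefficients may be complex, provided $g(0)$ is nondegenerate.

\subsection{The reduced Hamiltonian}

Let $\cW=\C[[x,p,h]]$ with the Moyal product, normalized by $[p_i,x_j]=h\delta_{ij}$. Put $\deg x=\deg p=1$ and $\deg h=2$, and write $O(m)$ for terms of degree at least $m$. The classical limit of $F\in\cW$ is $F^0=F|_{h=0}$. The Poisson bracket is $\{F^0,F_1^0\}=(h^{-1}[F,F_1])^0$.

Set $h=1/(\sqrt{-1}\,\lambda)$, $p_i=h\partial_{x_i}$ and $p_t=\kappa=h\partial_t$. The equation $-\Delta u=\lambda^2u$ says that $u$ is annihilated by
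\begin{equation}\label{eq:pencil}
\sigma^{-1}p_\mu\,\sigma G^{\mu\nu}p_\nu-1=:Q_2\kappa^2+Q_1\kappa+Q_0,\qquad \sigma=\sqrt{\det G}.
\end{equation}
Here $Q_j\in\cW$, $Q_2=1+O(2)$, $Q_1=O(2)$, and $Q_2+Q_1+Q_0=H_2+O(3)$. Solving degree by degree, we find a unique $K\in\cW$ with constant term $1$ such that
\begin{equation}\label{eq:K}
Q_2K^2+Q_1K+Q_0=0.
\end{equation}
The operator \eqref{eq:pencil} factors as $(Q_2\kappa+Q_1+Q_2K)(\kappa-K)$, and the first factor is elliptic near $\gamma$. We have $K=1+K_2+O(3)$ with $K_2=-H_2/2$, and $q(x,p,K^0)=1$. Hence, for $m\ge3$,
\begin{equation}\label{eq:dK}
\wt H-H=O(m)\quad\Longrightarrow\quad \wt K^0-K^0=-\tfrac12(\wt H-H)+O(m+1).
\end{equation}

\subsection{The quantum Birkhoff normal form}

Assume that the frequencies are rationally independent. Choose linear canonical coordinates $(y,z)$ with $\{y_i,z_j\}=\delta_{ij}$ and
\[
K_2=\sum_i\omega_iI_i,\qquad I_i=y_iz_i.
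\]
We call them \emph{normal coordinates}. Series in $I$ and $h$ are \emph{resonant}, and $\Pi$ is the projection onto them along the other monomials in $y,z$. Resonant series commute with one another, and $\Pi[R,F]=0$ when $R$ is resonant.

By the standard construction \cite{CVN08,Wei26}, there is an automorphism
\[
\cU F=e^{-v/h}Fe^{v/h},\qquad v=O(3),
\]
such that $B=\cU K$ is resonant. We always express $\cU F$ in the coordinates $(y,z)$. The QBNF $B$ is unique, and the \emph{normalizer} $\cU$ is unique up to conjugation by the exponential of a resonant element. The same holds in the classical limit. Point changes act by automorphisms of $\cW$ and leave $B$ unchanged.

Define linear forms $\alpha_i,\beta_i$ and quadratic forms $u_i$ of $\eta\in\C^d$ by
\[
\eta\cdot x=\sum_i\bigl(\alpha_i(\eta)y_i+\beta_i(\eta)z_i\bigr),\qquad u_i=\alpha_i\beta_i.
\]
The $x_j$ commute, so $\sum_i\alpha_i\wedge\beta_i=0$. The vertical vector $\eta^\sharp$, given by $(x,p)=(0,\eta)$, has normal coordinates $(\beta(\eta),-\alpha(\eta))$.

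Transversality means that $u_1,\dots,u_d$ have no common zero except $0$. In that case $u:\C^d\to\C^d$ is finite of degree $2^d$. Moreover, $\C[\eta]$ is free over $\C[u]$, with a homogeneous basis that contains $1,\eta_1,\dots,\eta_d$.

\begin{lemma}\label{lem:quadratic}
If $G$ is generic, then the $\omega_i$ are algebraically independent over $\Q$, and any $d$ of the $2d$ forms $\alpha_i,\beta_i$ are linearly independent. Moreover $\sum_{i\in S}\alpha_i\wedge\beta_i\neq0$ for every nonempty proper subset $S\subset\{1,\dots,d\}$.
\end{lemma}

\begin{proof}
The coefficients of $H_2$ satisfy no polynomial relation over $\Q$. It therefore suffices to note that complex quadratic forms realize arbitrary frequencies, together with $\alpha_i=\eta_i$ and $\beta_i=\sum_js_{ij}\eta_j$ for any symmetric matrix $(s_{ij})$. We can choose this matrix with all minors nonzero.

For the last claim, write $\beta_i=\sum_js_{ij}\alpha_j$. Independence gives $s_{ij}\ne0$. For $i\in S$ and $j\notin S$, this is the coefficient of $\alpha_i\wedge\alpha_j$ in the sum.
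\end{proof}

\subsection{The first variation}

Below, $\delta$ denotes a first variation that fixes $H_2$ and the normal coordinates. It may be differentiation along a family, or a derivation of the field $\C$ applied to all coefficients.

\begin{lemma}\label{lem:variation}
There are finitely many $Y_l,Z_l\in\cW$ and index pairs $(\mu_l,\nu_l)$, depending only on $G$, such that
\[
\delta B=\sum_l\Pi\,\cU\bigl(Y_l\,\delta G^{\mu_l\nu_l}Z_l\bigr).
\]
The sum of $Y_l(0)Z_l(0)$ over the indices with $(\mu_l,\nu_l)=(t,t)$ equals $-1/2$.
\end{lemma}

\begin{proof}
The variation of $\cU$ contributes a commutator with $B$, so $\delta B=\Pi\cU\,\delta K$. The map $Y\mapsto KYQ_2+Y(Q_2K+Q_1)$ is twice the identity plus terms that raise the degree. Let $Y=\frac12+O(1)$ be the preimage of $1$. Vary \eqref{eq:K}, multiply on the left by $Y$, and use $\Pi\cU(FK)=\Pi\cU(KF)$. This gives
\[
\delta B=-\Pi\cU\bigl(Y(\delta Q_2K^2+\delta Q_1K+\delta Q_0)\bigr).
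\]
The variation of \eqref{eq:pencil} is
\[
p_\mu\delta G^{\mu\nu}p_\nu+[p_i,\delta\log\sigma]G^{i\nu}p_\nu,\qquad \delta\log\sigma=-\tfrac12G_{\mu\nu}\delta G^{\mu\nu}.
\]
This yields the stated form. Only the term $-Y\delta G^{tt}K^2$ has $Y_l(0)Z_l(0)\ne0$.
\end{proof}

\section{The phase of the first variation}\label{sec:phase}

Introduce variables $c=(c_1,\dots,c_d)$ and the Gaussian average
\[
\langle F\rangle=\exp\Bigl(h\sum_ic_i\partial_{y_i}\partial_{z_i}\Bigr)F\Big|_{y=z=0}\in\C[[c,h]].
\]
It satisfies $\langle F\rangle=\langle\Pi F\rangle$ and is injective on resonant series. For $f\in\C[[x]]$ and $\Phi\in\C[\xi][[c,h]]$, put $(f,\Phi)=\Phi(\partial_x)f(0)$. Lemma~\ref{lem:variation} becomes
\begin{equation}\label{eq:rows}
\langle\delta B\rangle=\sum_l(\delta G^{\mu_l\nu_l},\Phi_l),\qquad \Phi_l=\langle\cU(Y_le^{\xi\cdot x}Z_l)\rangle.
\end{equation}
From now on $\eta=h\xi$.

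\begin{lemma}\label{lem:wkb}
There are a series $\psi(\eta,c)=c\cdot u(\eta)+O(|\eta|^3)$ and formal maps $\rho^\pm(\eta,c)$ into phase space, depending only on the classical limit of $\cU$, such that for all $Y,Z\in\cW$
\[
\langle\cU(Ye^{\xi\cdot x}Z)\rangle=e^{\psi/h}a(\eta,c,h),\qquad a|_{h=0}=a_0(\eta,c)\,Y^0(\rho^+)Z^0(\rho^-).
\]
Here $a\in\C[c][[\eta,h]]$, and $a_0=1+O(|\eta|)$ is independent of $Y,Z$. The maps $\rho^\pm$ vanish at $\eta=0$, and their parts linear in $\eta$ are
\begin{equation}\label{eq:rho}
\rho_1^\pm:\qquad y_i=(c_i\pm\tfrac12)\beta_i(\eta),\qquad z_i=(c_i\mp\tfrac12)\alpha_i(\eta).
\end{equation}
\end{lemma}

\begin{proof}
Give $\eta$ degree one and $c$ degree zero. Consider symbols $e^{S/h}a$, where $S$ is a power series in $\eta,y,z$ and $a$ is a power series in $\eta,y,z,h$. Left or right multiplication by $F\in\cW$ preserves this form. Modulo $h$ it multiplies $a$ by $F^0(\rho+X_S/2)$ or $F^0(\rho-X_S/2)$ respectively, where $\rho=(y,z)$ and $X_S=(\partial_zS,-\partial_yS)$. Thus $Ye^{\xi\cdot x}Z$ has phase $\eta\cdot x$ and leading amplitude $Y^0(\rho+\eta^\sharp/2)Z^0(\rho-\eta^\sharp/2)$.

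The normalizer and the Gaussian operator are the time-one maps of
\[
\partial_s\Sigma=h^{-1}[\Sigma,v],\qquad \partial_s\Sigma=h\sum_ic_i\partial_{y_i}\partial_{z_i}\Sigma.
\]
Substituting $\Sigma=e^{S/h}a$ gives, respectively,
\[
\partial_sS=v^0(\rho-X_S/2)-v^0(\rho+X_S/2),\qquad \partial_sS=\sum_ic_i\,\partial_{y_i}S\,\partial_{z_i}S.
\]
In each case $a$ satisfies a linear equation without negative powers of $h$. Modulo $h$ this is a first-order transport equation.

All these equations can be solved degree by degree, with polynomial dependence on $s$ and $c$. For the first flow the right side involves only lower degrees, since $v=O(3)$. For the second, the part that preserves the degree lowers the degree in $(y,z)$. A transport equation composes the amplitude with a formal map and multiplies it by a fixed factor. Setting $y=z=0$ proves the formula. The lowest-order terms are those of the case $v=0$, where the average is an explicit Gaussian integral.
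\end{proof}

\begin{lemma}\label{lem:phase}
The phase has the following properties.
\begin{enumerate}
\item[(a)] Suppose that $\delta\cU=\cU\circ h^{-1}[\,\cdot\,,v]$ with $v=O(2)$, where a quadratic part of $v$ moves the normal coordinates. Then $\delta\psi=v^0(\rho^-)-v^0(\rho^+)$. The phase does not depend on the choice of normalizer.
\item[(b)] Along the point changes generated by a vector field $V(x)=O(|x|^2)$, with a suitable orientation, $\partial_s\psi=\eta\cdot V(\partial_\eta\psi)$.
\item[(c)] Gauge changes and the reversal preserve $\psi$ and $B^0$. The reversal interchanges $\alpha_i$ and $\beta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $x_je^{\xi\cdot x}=e^{\xi\cdot x}x_j=\partial_{\xi_j}e^{\xi\cdot x}$ and $[p_j,e^{\xi\cdot x}]=\eta_je^{\xi\cdot x}$. Also $\langle[R,\cdot\,]\rangle=0$ for resonant $R$. Lemma~\ref{lem:wkb} therefore gives
\begin{equation}\label{eq:pairs}
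x(\rho^\pm)=\partial_\eta\psi,\qquad p(\rho^+)-p(\rho^-)=\eta,\qquad F^0(\rho^+)=F^0(\rho^-)\ \text{ if $\cU F$ is resonant}.
\end{equation}
The formula in (a) is the leading term of $\delta\langle\cU e^{\xi\cdot x}\rangle=h^{-1}\langle\cU[e^{\xi\cdot x},v]\rangle$. Independence of the normalizer follows from \eqref{eq:pairs}. For (b), take $v^0=-p\cdot V(x)$.

A gauge change replaces $q(x,p,\kappa)$ by $q(x,p+s\kappa\nabla\varphi,\kappa)$, so that $\partial_sK^0=\{K^0,\varphi K^0\}$. Hence $B^0$ is unchanged, and the classical normalizer varies by $v^0=-\varphi K^0$. By \eqref{eq:pairs}, this function takes equal values at $\rho^\pm$.

The reversal replaces $K^0(x,p)$ by $K^0(x,-p)$. Compose $\cU$ on one side with $p\mapsto-p$, and on the other with $y\leftrightarrow z$. Both substitutions are anti-automorphisms. The first fixes $e^{\xi\cdot x}$, and the second fixes $I$ and $\langle\cdot\rangle$. The composite is a classical normalizer of the reversed metric with the same phase.
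\end{proof}

We record the lowest-order form of (a). Suppose that $H$ undergoes a perturbation $\delta H=O(m)$ with $m\ge3$, either finite or infinitesimal. The classical normalizer can be corrected by a generator $v_m+O(m+1)$. By \eqref{eq:dK},
\begin{equation}\label{eq:homological}
\delta B^0=-\tfrac12\delta H_m+\{K_2,v_m\}+O(m+1),\qquad
\delta\psi=v_m(\rho_1^-)-v_m(\rho_1^+)+O(|\eta|^{m+1}).
\end{equation}

We also need a second grading. Assign \emph{weight} $1$ to $\eta$ and $c$, and weight $3$ to $h$. Then
\[
\psi=\psi_0+(\text{weight}\ge4),\qquad \psi_0=c\cdot u(\eta)+P(\eta),
\]
where $P(\eta)=-\frac14v_3(\eta^\sharp)$ and $\{K_2,v_3\}=H_3/2$. The expansion of $e^{P(\eta)/h}=e^{h^2P(\xi)}$ produces the powers of the third-order operator $P(\partial_x)$. This is the analogue of the operator $M_3$ of \cite{Wei26}.

\begin{lemma}\label{lem:cubic}
If $G$ is generic, then $P$ takes $2^d$ distinct values on a general fiber of $u$. Moreover, $(u,P):\C^d\to\C^{d+1}$ is an immersion outside a set of codimension at least two.
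\end{lemma}

\begin{proof}
The admissible $H_3$ are exactly the cubics that vanish on $x=0$. On $x=0$, the terms of $v_3$ linear in $x$ contribute $\partial_pK_2\cdot\partial_xv_3$ to $\{K_2,v_3\}$. This can be any cubic in $p$, because $g(0)$ is nondegenerate. So $v_3|_{x=0}$ can be prescribed freely, and the linear map $H_3\mapsto P$ is onto.

Let $\Bbbk$ be the algebraic closure of the field generated by the coefficients of $H_2$. Then $u$ is defined over $\Bbbk$, and the coefficients of $P$ are algebraically independent over $\Bbbk$.

Take a fiber of $u$ defined over $\Bbbk$ with $2^d$ distinct points. Two of them are either opposite or linearly independent. Some cubic form separates them, and hence so does $P$.

Since $u$ is finite, it is an immersion on a dense open subset of each component of its ramification divisor. On each component choose a nonzero $\Bbbk$-point at which $du$ has corank one. Some cubic form has nonzero derivative along the kernel there, and hence so does $P$.
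\end{proof}

\section{The incidence relation and a Hamilton--Jacobi equation}\label{sec:HJ}

The next lemma replaces the dimension count in the incidence argument of \cite{Wei26}.

\begin{lemma}\label{lem:derivation}
Let $G$ be generic and let $E\subset\C$ be finite. There is $m_0$ such that, for every homogeneous polynomial $f(x)$ of degree at least $m_0$, some derivation $\delta$ of $\C$ vanishes on $E$ and satisfies $\delta H=f$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of coefficients of $H-1$. Choose $E_0\subset E$ to be a transcendence basis of $\Q(\mathcal X,E)$ over $\Q(\mathcal X)$. Then $E$ is algebraic over $\Q(\mathcal X_0,E_0)$ for some finite $\mathcal X_0\subset\mathcal X$. A derivation can be prescribed arbitrarily on the algebraically independent set $\mathcal X\cup E_0$. If it vanishes on $\mathcal X_0\cup E_0$, it vanishes on $E$.
\end{proof}

We always include in $E$ the coefficients of $H_2$ and $\wt H_2$, the frequencies, and the coefficients of both systems of normal coordinates.

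Let $\su_1,\dots,\su_d$ and $\tau$ be indeterminates of weights $2$ and $3$ respectively. Define a homomorphism
\[
\pi:\C[[c,\su]][\tau]\to\C[[\eta,c]],\qquad \pi(c)=c,\quad\pi(\su)=\partial_c\psi,\quad\pi(\tau)=\eta\cdot\partial_\eta\psi-\psi.
\]
The lowest-weight parts of $\pi(\su)$ and $\pi(\tau)$ are $u$ and $c\cdot u+2P$. For a transversal metric, lifting a homogeneous basis shows that $\C[[\eta,c]]$ is free of rank $N=2^d$ over $\C[[c,\su]]$.

For generic $G$, let $\sF(c,\su,\tau)$ be the characteristic polynomial of multiplication by $\pi(\tau)$. It is monic of degree $N$ in $\tau$, and $\pi(\sF)=0$. Its lowest-weight part is
\begin{equation}\label{eq:F0}
\sF_0=\prod_{u(\eta)=\su}\bigl(\tau-c\cdot\su-2P(\eta)\bigr).
\end{equation}
By Lemma~\ref{lem:cubic}, $\sF_0$ has simple roots for general $\su$. Taking lowest-weight parts, we see that $\ker\pi$ contains no nonzero polynomial of degree less than $N$ in $\tau$.

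\begin{proposition}\label{prop:HJ}
Let $G$ be generic and $\wt G$ transversal, possibly complex. If $\wt B-B$ is a linear combination of the $I_i$, then $\wt\pi(\sF)=0$.
\end{proposition}

\begin{proof}
Let $\cR_0$ be the ring of formal series in the operators $c_i$, $h\partial_{c_i}$ and $h$. The element $h$ is central, $\cR_0$ is $h$-adically complete, and $\cR_0/h=\C[[c,\su]]$. Hence $\cR_0$ is a Noetherian domain.

Let $\cR=\cR_0[h^2\partial_h]$. Reduction modulo $h$ is a multiplicative symbol map $\cR\to\C[[c,\su]][\tau]$. The ring $\cR$ acts on $\C[[c,h]]$ and, at fixed $\xi$, on $\C[\xi][[c,h]]$. These actions commute with the pairing $(f,\cdot)$.

The subspace $\cM=e^{\psi/h}\C[[\eta,c,h]]$ is invariant. Indeed, on amplitudes,
\[
h\partial_c\ \text{ acts as }\ \partial_c\psi+h\partial_c,\qquad
h^2\partial_h\ \text{ acts as }\ \eta\cdot\partial_\eta\psi-\psi+h\eta\cdot\partial_\eta+h^2\partial_h.
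\]
So an operator with symbol $r$ multiplies the leading amplitude by $\pi(r)$. The same holds for $\wt\cM$ and $\wt\pi$.

\emph{An annihilator for $\wt G$.} By transversality and $h$-adic lifting, $\wt\cM$ is generated by $N$ elements over $\cR_0$. A Noetherian ring admits no embedding $\cR_0^{N+1}\to\cR_0^N$. Therefore, for nonzero $\Psi\in\wt\cM$, the elements $(h^2\partial_h)^j\Psi$ with $0\le j\le N$ are linearly dependent. After dividing the relation by a power of $h$, we obtain an operator that kills $\Psi$ and has a nonzero symbol $r$ of degree at most $N$ in $\tau$. The first nonzero $h$-coefficient of the amplitude of $\Psi$ shows that $\wt\pi(r)=0$.

Apply this to $\wt\Phi_1$, then to the image of $\wt\Phi_2$ under the operator just found, and so on, skipping zero elements. The product $R$ of these operators kills every $\wt\Phi_l$ in \eqref{eq:rows}. Its symbol is a product of nonzero polynomials $r_j\in\ker\wt\pi$, each of degree at most $N$.

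\emph{Transfer to $G$.} Let $\delta$ be a derivation from Lemma~\ref{lem:derivation}. Then $\delta G^{tt}=f$, the other components of $\delta G^{\mu\nu}$ vanish, and $\delta B=\delta\wt B$. Let $\Phi=e^{\psi/h}a$ be the sum of the $\Phi_l$ with $(\mu_l,\nu_l)=(t,t)$. By Lemma~\ref{lem:variation}, $a(0)=-1/2$. From \eqref{eq:rows},
\[
(f,R\Phi)=R\langle\delta B\rangle=R\langle\delta\wt B\rangle=0.
\]
This holds for all homogeneous $f$ of degree at least $m_0$. Hence $R\Phi$ has bounded degree in $\xi$.

Suppose that $R\Phi\ne0$, and give $\xi$ weight $-2$. The lowest-weight part of $R\Phi$ is then a nonzero polynomial times $\exp(hc\cdot u(\xi)+h^2P(\xi))$. This has unbounded degree in $\xi$, a contradiction. Thus $R\Phi=0$.

Since $a(0)\neq0$ and $\C[[\eta,c]]$ is a domain, $\pi(r_j)=0$ for some $j$. Division by $\sF$ gives $r_j=e\sF$ with $0\neq e\in\C[[c,\su]]$. Finally $\wt\pi(r_j)=0$ and $\wt\pi(e)\ne0$, so $\wt\pi(\sF)=0$.
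\end{proof}

\section{Determination of the Taylor series}\label{sec:recovery}

Throughout this section $G$ and $\wt G$ satisfy the hypotheses of Theorem~\ref{thm:main}. We apply complex formal changes \eqref{eq:change} to $\wt G$ until it equals $G$.

\subsection{Recovery of the phase}

\begin{proposition}\label{prop:phase}
After a point change of $\wt G$, we have $\wt\psi=\psi$.
\end{proposition}

\begin{proof}
Point changes preserve $\wt B$ and transversality, so Proposition~\ref{prop:HJ} remains available after each of them.

The lowest-weight part of $\wt\pi(\sF)=0$ says that $(\wt u,\wt P)$ maps $\C^d$ into the image of $(u,P)$. This map is dominant, because $\wt u$ is finite. By Lemma~\ref{lem:cubic}, $(u,P)$ is finite and birational onto its image, so it is the normalization of that image. Hence $(\wt u,\wt P)=(u,P)\circ\Lambda$ for a unique polynomial map $\Lambda$. By uniqueness $\Lambda$ commutes with scaling, so it is linear. It is invertible because $\wt u$ is finite. A linear change of $x$ now gives $\wt\psi_0=\psi_0$.

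Suppose that $\wt\psi-\psi$ has a nonzero lowest part $\theta$, of weight $k\ge4$. Write $\mathcal E=\eta\cdot\partial_\eta$, and let $J$ be the Jacobian matrix of $u$. Put $\nabla_uP=(J^T)^{-1}\nabla P$, a rational vector function homogeneous of degree one in $\eta$. The lowest-weight part of $\wt\pi(\sF)-\pi(\sF)=0$ is
\[
\partial_\su\sF_0\cdot\partial_c\theta+\partial_\tau\sF_0\,(\mathcal E-1)\theta=0,
\]
with $\sF_0$ evaluated at $(c,u,c\cdot u+2P)$. Since the roots in \eqref{eq:F0} are simple, this means
\begin{equation}\label{eq:linHJ}
\mathcal E\theta-(c+2\nabla_uP)\cdot\partial_c\theta=\theta.
\end{equation}

The vector field on the left annihilates $\mathbf x:=\partial_\eta\psi_0=J^Tc+\nabla P$. Write $\theta=\vartheta(\eta,\mathbf x)$, where $\vartheta$ is polynomial in $\mathbf x$ and rational in $\eta$. Then \eqref{eq:linHJ} says that $\vartheta$ is homogeneous of degree one in $\eta$. As $\mathbf x$ has weight two, $k=2j+1$ is odd and $\vartheta$ is homogeneous of degree $j\ge2$ in $\mathbf x$. Consequently
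\[
\vartheta(\eta,J^Tc+s\nabla P)=s^j\theta(\eta,c/s)
\]
is a polynomial in $(\eta,c,s)$.

Wherever $(u,P)$ is an immersion, the map $(c,s)\mapsto J^Tc+s\nabla P$ has a local holomorphic right inverse, so $\vartheta$ is regular there. By Lemma~\ref{lem:cubic}, $\vartheta$ is regular outside codimension two. It is therefore a polynomial, and so it is linear in $\eta$. Thus
\[
\theta=\eta\cdot V(\partial_\eta\psi_0)
\]
for a polynomial vector field $V$ of degree $j$. By Lemma~\ref{lem:phase}(b), a point change generated by $V$ removes $\theta$ and otherwise alters only higher weights. The successive changes have increasing order, so their composition converges formally.
\end{proof}

\subsection{Perturbations that preserve the phase}

\begin{lemma}\label{lem:pairs}
Let $G$ be generic. If a polynomial $v$ satisfies $v(\rho_1^+)=v(\rho_1^-)$ for all $(\eta,c)$, then $v\in\C[x,I]$.
\end{lemma}

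\begin{proof}
The map $(x,I):\C^{2d}\to\C^{2d}$ has homogeneous components. It vanishes only at the origin, because $I_i(\eta^\sharp)=-u_i(\eta)$. Hence it is finite.

Two points of one fiber have the form $(y,z)\pm\eta^\sharp/2$, where
\[
\alpha_i(\eta)y_i=\beta_i(\eta)z_i\qquad(1\le i\le d).
\]
If no pair $(\alpha_i(\eta),\beta_i(\eta))$ vanishes, the two points are $\rho_1^\pm(\eta,c)$ for some $c$. Suppose instead that $\eta\ne0$ and that exactly $s\ge1$ pairs vanish. By Lemma~\ref{lem:quadratic}, $\eta$ then lies in one of finitely many subspaces of dimension $d-2s$. Such configurations form a set of dimension at most $(d-2s)+(d+s)<2d$, so they do not occur in a general fiber.

Thus $v$ is constant on general fibers, and it is a rational function of $(x,I)$. It is also integral over $\C[x,I]$, so it is a polynomial in $(x,I)$.
\end{proof}

\begin{lemma}\label{lem:gauge}
Let $G'$ have the same normal coordinates as a generic $G$, with rationally independent frequencies that may differ from those of $G$. Consider a finite or infinitesimal perturbation of $G'$ such that, for some $m\ge3$,
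\[
\delta H'=O(m),\qquad\delta B'^0=O(m+1),\qquad\delta\psi'=O(|\eta|^{m+1}).
\]
Then a gauge change of degree $m$ makes $\delta H'=O(m+1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:homological} and Lemma~\ref{lem:pairs}, we can write $v_m=\sum_\ell\varphi_\ell(x)I^\ell$, and
\[
\tfrac12\delta H'_m=\{K_2',v_m\}=\sum_\ell(\partial_pK_2'\cdot\nabla\varphi_\ell)\,I^\ell.
\]
Let $j$ be the largest $|\ell|$ for which $\varphi_\ell$ is nonconstant, and suppose that $j\ge1$. The left side has degree at most two in $p$. So the part of degree $2j+1$ in $p$ vanishes:
\[
\sum_{|\ell|=j}\bigl(g'(0)^{-1}p\cdot\nabla\varphi_\ell(x)\bigr)u(p)^\ell=0.
\]
The $p_i$ are linearly independent over $\C[u(p)]$, and the $u_i$ are algebraically independent. Hence all these $\nabla\varphi_\ell$ vanish, a contradiction.

Therefore $v_m=\varphi(x)+(\text{resonant terms})$ and $\delta H'_m=2\{K_2',\varphi\}$. The gauge change $\varphi$ removes this term.
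\end{proof}

\subsection{Recovery of the quadratic part}

\begin{proposition}\label{prop:quadratic}
After a change \eqref{eq:change} of $\wt G$, we have $\wt H_2=H_2$, $\wt\psi=\psi$ and $\wt B^0=B^0$, with the same normal coordinates.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:phase} we may assume that $\wt\psi=\psi$. In particular $\wt\alpha_i\wt\beta_i=\alpha_i\beta_i$. After rescaling the normal coordinates, $(\wt\alpha_i,\wt\beta_i)$ equals $(\beta_i,\alpha_i)$ for $i$ in some set $S$, and $(\alpha_i,\beta_i)$ otherwise.

Both $\sum\alpha_i\wedge\beta_i$ and $\sum\wt\alpha_i\wedge\wt\beta_i$ vanish, so $\sum_{i\in S}\alpha_i\wedge\beta_i=0$. By Lemma~\ref{lem:quadratic}, $S$ is either empty or the full index set. In the second case apply the reversal, after which $S$ is empty.

The linear symplectic map that matches the two systems of normal coordinates now preserves $x$. It is therefore $p\mapsto p+\nabla\varphi$ with $\varphi$ quadratic. After this gauge change the normal coordinates coincide. By Lemma~\ref{lem:phase}(c) we still have
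\begin{equation}\label{eq:same}
\wt\psi=\psi,\qquad \wt B^0-B^0=\sum_i\mu_iI_i,\qquad\mu=\wt\omega-\omega.
\end{equation}

It remains to prove that $\mu=0$. Take a large even $m$ and a vector $\zeta\in\C^d$. Let $\delta$ be a derivation from Lemma~\ref{lem:derivation} with $\delta H=f=(\zeta\cdot x)^m$. By \eqref{eq:same},
\[
\delta\wt\psi=\delta\psi=O(|\eta|^m),\qquad \delta\wt B^0=\delta B^0=O(m).
\]
Applying Lemma~\ref{lem:gauge} repeatedly, we modify $\delta\wt H$ by an infinitesimal gauge change so that $\delta\wt H=O(m)$. Then \eqref{eq:homological} and Lemma~\ref{lem:pairs} give
\[
-\tfrac12f+\{K_2,v_m\}=-\tfrac12\delta\wt H_m+\{\wt K_2,\wt v_m\},\qquad \wt v_m-v_m\in\C[x,I].
\]

Restrict the first identity to $x=0$. There $f$ vanishes, and so does $\delta\wt H_m$, since $m>2$. As $m$ is even, the expression of $\wt v_m-v_m$ in $(x,I)$ has no term linear in $x$. Its bracket with $\wt K_2$ therefore vanishes on $x=0$ as well. We obtain
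\[
\{\wt K_2-K_2,v_m\}=0\quad\text{on }x=0.
\]

Write $f=\sum f_{ab}y^az^b$. The nonresonant part of $v_m$ is $\frac12\sum_{a\neq b} f_{ab}y^az^b/(\omega\cdot(b-a))$. Evaluate the last identity at $\zeta^\sharp$, where $\alpha_i(\zeta)y_i=u_i(\zeta)$ and $\beta_i(\zeta)z_i=-u_i(\zeta)$. This gives
\[
\sum_{\substack{|a|+|b|=m\\ a\ne b}}\frac{m!}{a!\,b!}\,\frac{\mu\cdot(b-a)}{\omega\cdot(b-a)}\,(-1)^{|b|}u(\zeta)^{a+b}=0.
\]
Since $\zeta$ is arbitrary and $u$ is onto, this is a polynomial identity in $u$. The coefficient of $u_i^m$ is $-(-1)^{m/2}\binom{m}{m/2}\mu_i/\omega_i$. Hence $\mu_i=0$ for every $i$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:quadratic} we may assume that $\wt H-H=O(3)$, $\wt\psi=\psi$ and $\wt B^0=B^0$. If $\wt H-H=O(m)$, Lemma~\ref{lem:gauge} provides a gauge change of degree $m$ after which $\wt H-H=O(m+1)$. This change preserves $\wt\psi$ and $\wt B^0$. By induction, there is a complex formal change $\Gamma$ of the form \eqref{eq:change} with $\Gamma^*\wt G=G$.

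Both original series are real, so $\Gamma^{-1}\overline\Gamma$ preserves $G$. Its point part $\chi$ preserves $g$ and $w$. By genericity, the Hessian of $w$ at $0$ has simple eigenvalues with respect to $g(0)$. Hence $d\chi(0)$ is diagonal, with entries $\pm1$, in an eigenbasis. Again by genericity, the diagonal entries of $\nabla^3w(0)$ in this basis are nonzero, so $d\chi(0)$ is the identity. A formal isometry is determined by its $1$-jet, so $\chi$ is the identity.

Finally, $dA\ne0$ excludes the reversal, and then the gauge part vanishes. Thus $\Gamma=\overline\Gamma$.
\end{proof}

\section{From the spectrum to the metric}\label{sec:spectral}

We use the theorem that wave invariants determine the QBNF \cite{Gui96,Zel98a,ISZ02} in the following form.

\begin{proposition}\label{prop:wave}
Let $\gamma,\wt\gamma$ be simple geodesic orbits of length $2\pi$ in isospectral manifolds. Suppose that $\omega_1,\dots,\omega_d,\sqrt{-1}$ are rationally independent. Then the frequencies of $\wt\gamma$ can be labeled so that $\wt\omega-\omega\in\sqrt{-1}\,\Z^d$ and $\wt B-B=\sum_i(\wt\omega_i-\omega_i)I_i$.
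\end{proposition}

We recall how this reads in our notation. By the factorization following \eqref{eq:K}, microlocal solutions near $\gamma$ satisfy $h\partial_tu=Ku$. So the quantum monodromy operator is $\mathsf M=e^{2\pi K/h}$.

By the trace formula of \cite{SZ02}, the Fourier transform of the wave trace, localized near the length $2\pi r$, is asymptotic to a universal multiple of $r^{-1}\partial_\lambda\Tr\mathsf M^r$. The two orientations contribute equally. In normal form,
\[
\Tr\mathsf M^r\sim\epsilon_re^{2\pi r/h}\Bigl\langle\exp\bigl(2\pi r(B-1-K_2)/h\bigr)\Bigr\rangle\Big|_{c_i=-\frac12\coth(\pi r\omega_i)}.
\]
Here $|\epsilon_r|=|\det(1-\mathsf P^r)|^{-1/2}$, where $\mathsf P$ is the linear Poincar\'e map.

These determinants determine the multipliers $e^{\pm2\pi\omega_i}$, by Fried's theorem \cite{Fri88}. The lowest homogeneous term of degree at least four in $\wt B-B$ then has vanishing average at all the displayed values of $c$. These values are Zariski dense, by nonresonance, so that term is zero.

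\begin{proof}[Proof of Theorem~\ref{thm:marked}]
Rescale both metrics so that the common length is $2\pi$. By Lemma~\ref{lem:quadratic}, Proposition~\ref{prop:wave} applies. Theorem~\ref{thm:main} then gives a real formal isometry between points of $\gamma$ and $\wt\gamma$. In geodesic normal coordinates this map is linear. Since both metrics are analytic, it is a local isometry. A local isometry between complete simply connected analytic manifolds extends to a global one \cite[Ch.~VI, \S6]{KN63}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\mathcal G$ be the set given by Proposition~\ref{prop:bumpy}. For $G\in\mathcal G$ the length spectrum is discrete, and every geodesic orbit is generic and simple. For each length $T$, the fixed set of the time-$T$ geodesic flow on the unit sphere bundle is clean. It consists of one family and its time reversal. This family has dimension $e=1$ if $T$ is a multiple of the length of a geodesic orbit, and $e=2$ otherwise.

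By \cite[Theorem~4.5]{DG75}, the Fourier transform of the wave trace localized at $T$ has exact order $\lambda^{(e-1)/2}$. There is no cancellation, since the two orientations contribute equally. The smallest $T$ at which the order is $\lambda^0$ is the length of the shortest orbit. This length is therefore a spectral invariant on $\mathcal G$, and Theorem~\ref{thm:marked} applies to the shortest orbits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
Let $\lambda_j(k)^2$ be the $j$th eigenvalue of weight $k$, and let $L$ be the length of $\gamma$. We use the harmonic approximation at the unique nondegenerate minimum of $w^{-2}$; see \cite{Mat95} for the magnetic case. It gives $\lambda_j(k)\sim2\pi k/L$ as $k\to+\infty$. So $L=\wt L$, and we rescale to $L=2\pi$. It then gives
\[
\lambda_j(k)=k+e_j+o(1),
\]
where the $e_j$ enumerate the numbers $\sum_i|\omega_i|(m_i+\frac12)$ with $m\in\Z_{\ge0}^d$. These numbers determine the $|\omega_i|$. Taking the $y_i$ to be annihilation operators, we may thus assume that $\wt\omega=\omega$. The $e_j$ are distinct, by Lemma~\ref{lem:quadratic}.

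Let $b_m(h)$ be the eigenvalue of $B$ on the $m$th Hermite function. Apply $e^{v/h}$ to this function and multiply by $e^{tb_m/h}$. The result is a formal solution of $-\Delta u=\lambda^2u$. It has weight $k$ when
\[
\lambda\, b_m\bigl(1/(\sqrt{-1}\,\lambda)\bigr)=k.
\]
Truncation gives quasimodes of arbitrarily high order. Since the $e_j$ are distinct, this equation yields the full asymptotic expansion of the corresponding $\lambda_j(k)$. Hence $\wt b_m=b_m$ for all $m$, and so $\wt B=B$. We conclude as in the proof of Theorem~\ref{thm:marked}. The last assertion is part of Proposition~\ref{prop:bumpy}.
\end{proof}

\appendix

\section{Generic properties of invariant analytic metrics}

The arguments below adapt the usual proofs of bumpy metric theorems \cite{Ano82,Whi91} to invariant perturbations.

\begin{proposition}\label{prop:bumpy}
For a semifree action, there is a dense $G_\delta$ subset of $X_+$ on which all geodesic orbits are generic and have distinct lengths. For a free action it can be chosen so that, in addition:
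\begin{enumerate}
\item[(a)] if a closed geodesic $c$ does not run along an orbit, its periodic Jacobi fields are spanned by $\dot c$ and $\partial_t$;
\item[(b)] two closed geodesics of equal length differ only by the action, a time shift, and possibly orientation.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $X$ is dense among invariant smooth tensors, it surjects onto every finite jet space at a point with trivial isotropy. Consider a condition on jets that depends on $e$ parameters and has codimension greater than $e$. By the Sard--Smale theorem, it holds only on a meager subset of $X_+$.

\emph{Step 1: generic orbits.} Work in one of countably many charts $(t,x)$. At a critical point $x_0$ of $w$, the form \eqref{eq:G} is obtained by a translation, a linear change of $t$ and a rescaling. Fix a nonzero rational polynomial in the resulting coefficients. Its vanishing, together with $dw(x_0)=0$, has codimension $d+1$, while $x_0$ provides only $d$ parameters. There are countably many such polynomials, so generically all geodesic orbits are generic. In particular all their iterates are nondegenerate.

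In Steps 2--4 the action is free.

\emph{Step 2: an arc that is traversed once.} Let $c$ be a unit speed geodesic with momentum $k=G(\dot c,\partial_t)$. Its projection $x(s)$ to $M/S^1$ moves in the magnetic field $k\,dA$ and the potential $k^2w^{-2}/2$, and $|\dot x|^2=1-k^2w^{-2}$.

Generically, $dA(\dot x,\cdot)$ does not vanish identically on any arc with $\dot x\neq0$. To see this, fix a vector $e$ independent of $\dot x$. The $j$th derivative of $dA(\dot x,e)$ equals $(\dot x\cdot\partial)^jdA(\dot x,e)$ plus terms with fewer derivatives of $A$. So the vanishing of the derivatives of orders $0,\dots,2d$ gives $2d+1$ independent conditions, against $2d$ parameters for the initial data.

Now let $c$ be closed, with $x(s)$ nonconstant of minimal period $T_0$. Then $c(s+T_0)$ is the rotation of $c(s)$ through an angle $\theta\in2\pi\Q$. By analyticity, $x$ either has finitely many self-intersections or traverses some arc twice per period. In the second case the two speeds agree, since speed depends only on position. Equal velocities would contradict the minimality of $T_0$. Opposite velocities force $k\,dA(\dot x,\cdot)=0$ on the arc. This was excluded for $k\ne0$, and for $k=0$ the curve $x$ is a geodesic, which cannot reverse. So there is an arc with $\dot x\neq0$ that is traversed exactly once per period.

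\emph{Step 3: nondegeneracy over one period.} Fix $\theta\in2\pi\Q$. Consider the energy on loops that close up to rotation by $\theta$, modulo time shifts and the action. Let $Y$ be a Jacobi field of $c$ with this twisted periodicity. Suppose that the derivative of $\int\delta G(\dot c,\dot c)\,ds$ along $Y$ vanishes for all invariant $\delta G$ supported over the arc.

Take $\delta G=\phi G$ with $\phi$ vanishing on the arc. This shows that $Y=a\,\partial_t+b\,\dot c$ over the arc. For general $\delta G$ the derivative is then
\[
\int\bigl(2a'\,\delta G(\partial_t,\dot c)+b'\,\delta G(\dot c,\dot c)\bigr)\,ds.
\]
Hence $a'=b'=0$, and $Y$ is a constant combination of $\partial_t$ and $\dot c$ everywhere. By the density of $X$, this is the transversality required for the Sard--Smale theorem. So generically all these critical points are nondegenerate modulo symmetry. They persist under perturbation and, by separability, lie on countably many local branches.

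\emph{Step 4: iterates.} Fix such a branch and a closed $r$-fold iterate of it. Let $\phi\ge0$ be supported near the arc and vanish on $x(\R)$, with positive normal Hessian on a subarc. The perturbation $\delta G=\phi G$ keeps $c$ a geodesic. It adds a positive multiple of $\int\nabla^2\phi(Y,Y)\,ds$ to the Hessian of the energy.

Suppose that this integral vanishes for a periodic Jacobi field $Y$ of the iterate. Let $Y_1$ be the difference between $Y$ and its twisted shift by $T_0$. Over the subarc $Y_1=a\,\partial_t+b\,\dot c$. Its linearized energy and momentum vanish, so $a'\partial_t+b'\dot c$ is orthogonal to both $\dot c$ and $\partial_t$. Hence $Y_1$ is a constant combination of $\partial_t$ and $\dot c$. Summing its $r$ shifts gives $rY_1=0$. By Step 3, $Y$ lies in the span of $\partial_t$ and $\dot c$.

The first variation of the Hessian is therefore positive definite on the kernel modulo symmetry. This remains true for an element of $X$ that is $C^\infty$-close to $\phi G$. So the iterate is nondegenerate on an open dense part of the branch, which proves (a).

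\emph{Step 5: lengths.} Along a branch, the variation of length is $\frac12\int\delta G(\dot c,\dot c)\,ds$. Let $c_1,c_2$ belong to families that are not iterates of a common one, up to orientation. If both run along orbits, take $\delta G$ supported near the first orbit.

Otherwise we may assume that $c_1$ does not run along an orbit. Choose an arc as in Step 2 for $c_1$, which $c_2$ either avoids or traverses once per period. In the latter case the two velocities are not proportional, even after applying the action. Take $\delta G=\phi\,\varsigma\otimes\varsigma$, where $\phi\geq0$ is supported near the arc and the invariant one-form $\varsigma$ kills $\dot c_2$ but not $\dot c_1$.

In each case the first length changes and the second does not. By the density of $X$, the two lengths agree only on a nowhere dense set. This proves (b), and the assertion about lengths of orbits for semifree actions.
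\end{proof}

\end{document}
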